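\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Ss}{\mathcal S}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Blow-up for the critical gKdV equation]{Negative energy blow-up for the critical generalized KdV equation below twice the soliton mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing critical generalized Korteweg--de Vries (gKdV) equation $\partial_tu+\partial_x^3u+\partial_x(u^5)=0$. We prove that every $H^1$ solution with negative energy and less than twice the mass of the soliton blows up in finite or infinite time. Under a mild decay condition on the right, the blow-up time is finite. The theorems of Merle and Martel--Merle gave these conclusions only in a small neighborhood of the solitons. The proof rests on an interaction functional whose time derivative is bounded by the energy.
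\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Initial Value Problem (IVP) for the focusing critical generalized Korteweg--de Vries (gKdV) equation,
\begin{equation}\label{gkdv}
\begin{cases}
\partial_tu+\partial_x^3u+\partial_x(u^5)=0,\quad x\in\R,\ t>0,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $u$ is real valued. The function $Q(x)=3^{1/4}\cosh^{-1/2}(2x)$ satisfies $Q''+Q^5=Q$ and generates the solitons $\pm\lambda^{1/2}Q(\lambda(x-x_0-\lambda^2t))$, $\lambda>0$, $x_0\in\R$. The flow preserves
\[
M[u]=\int u^2\,dx\qquad\text{and}\qquad E[u]=\frac12\int u_x^2\,dx-\frac16\int u^6\,dx,
\]
the mass and the energy. Every soliton has mass $M[Q]=\sqrt3\pi/2$ and zero energy. The local theory is due to Kenig, Ponce and Vega \cite{KPV}.

\begin{theorem}[Local well-posedness]\label{lwp}
For $u_0\in H^1(\R)$ the IVP \eqref{gkdv} has a maximal solution $u\in C([0,T);H^1)$, which conserves $M$ and $E$. On compact time intervals it depends continuously on $u_0$, and higher Sobolev regularity persists. If $T<\infty$, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
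\end{theorem}

Solutions with $M[u_0]<M[Q]$ are global and bounded in $H^1$ \cite{W1}. The question addressed here is whether negative energy forces blow-up. For the critical Schr\"odinger equation and data of finite variance, the answer comes from the virial identity \cite{G}. No substitute for that identity has been available for \eqref{gkdv}.

Let us review what is known. Merle \cite{M} proved that there is a small $\alpha^*>0$ such that blow-up occurs, in finite or infinite time, whenever
\begin{equation}\label{near}
E[u_0]<0\qquad\text{and}\qquad M[u_0]\le M[Q]+\alpha^*.
\end{equation}
His argument relies on the Liouville theorem of Martel and Merle \cite{MM1}. In \cite{MM2} these authors showed that the blow-up time is finite if, besides \eqref{near}, one has $\int_x^\infty u_0^2\le Cx^{-6}$ for $x>0$. Martel, Merle and Rapha\"el \cite{MMR1} classified the dynamics near $Q$ under stronger decay, and in \cite{MMR3} they showed that slowly decaying right tails can produce blow-up in infinite time. Particular blow-up solutions made of several solitons were constructed by Combet and Martel \cite{CM} and by Lan and Yuan \cite{LY}.

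Condition \eqref{near} keeps the solution close to a rescaled soliton for all time, and the works above proceed by expanding around solitons. To our knowledge, no blow-up criterion is known outside this perturbative regime. Our main result provides one.

\begin{theorem}\label{main}
Let $u_0\in H^1(\R)$ satisfy
\[
E[u_0]<0\qquad\text{and}\qquad M[u_0]<2M[Q],
\]
and let $u$ be the solution of \eqref{gkdv}, with maximal time $T\in(0,\infty]$. Then:
\begin{itemize}
\item[(i)] $\|u_x(t)\|_{L^2}\to\infty$ as $t\uparrow T$;
\item[(ii)] $T<\infty$, provided that
\begin{equation}\label{decay}
\int_0^\infty\Big(\int_x^\infty u_0^2(y)\,dy\Big)^{1/2}dx<\infty.
\end{equation}
\end{itemize}
\end{theorem}

For instance, the data $aQ$ with $1<a<\sqrt2$, and the data $ae^{-x^2}$ with $3\sqrt3<a^4<6\pi$, blow up in finite time. Condition \eqref{decay} holds if $\int_x^\infty u_0^2\le Cx^{-p}$ for some $p>2$, so (ii) improves on \cite{MM2} even under \eqref{near}. We do not treat masses $M[u_0]\ge2M[Q]$, for which the question remains open. On the way we obtain a Liouville theorem with no closeness assumption.

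\begin{theorem}\label{liouville}
Let $u\in C([0,\infty);H^1)$ solve \eqref{gkdv}, with $E[u_0]\le0$ and $0<M[u_0]<2M[Q]$. If $\{u(t,\cdot+x(t)):t\ge0\}$ is precompact in $H^1$ for some function $x(t)$, then $u$ is a soliton.
\end{theorem}

Our starting point is the rigidity argument of Farah, Linares, Pastor and Visciglia \cite{FLPV} for the defocusing supercritical equation, which builds on Tao \cite{T} and Dodson \cite{D}. A localized solution must transport any two conserved densities at the same mean speed. A translation invariant interaction functional measures the difference of the two speeds, so a sign for its derivative excludes such a solution, whatever its trajectory. In those works the densities are the mass and the energy, and the sign comes from the defocusing nonlinearity.

We keep this scheme and replace the energy density. Let $\theta(t,x)$ be the suitably normalized mass to the right of $x$. Then $b(\theta)u^2$ is a conserved density for every function $b$. Comparing its center with that of $u^2$ leads to functionals $\int G(\theta)\,dx$, the simplest of which is a multiple of $\iint|x-y|u^2(x)u^2(y)\,dxdy$. The new observation is that if $b\ge0$ solves
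\[
b''+\tfrac32\cot\theta\,b'+b=1,
\]
then the total flux of $(b(\theta)-1)u^2$ is at most $6E[u]$. Two such weights, one for each end of the solution, cover all masses below $2M[Q]$.

Several other ingredients are borrowed. The mass was used as a variable for sharp one-dimensional inequalities by Benguria and Loss \cite{BL}. Localization errors are averaged over many radii, as in \cite{CKSTT} and \cite{DM}. The almost monotonicity of the mass behind the soliton, based on Kato's identity \cite{K}, comes from \cite{MM1} and \cite{M}. Near $Q$, our functional plays the role of the $L^1$-type quantities in \cite{BSS}, \cite{MM2} and \cite{MMR1}.

The paper is organized in the following way. Section \ref{sec2} collects notation and standard facts. The weights and the flux inequality are the subject of Section \ref{sec3}. In Section \ref{sec4} we derive an interaction estimate and prove Theorem \ref{liouville}. Parts (i) and (ii) of Theorem \ref{main} are proved in Sections \ref{sec5} and \ref{sec6}, respectively.

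\section{Notation and Preliminaries}\label{sec2}

The letters $c$ and $C$ stand for positive constants whose values may change, and $a\lesssim b$ means $a\le Cb$. Integrals without limits are taken over $\R$. Set $\kappa=\pi/M[Q]=2/\sqrt3$. For $v\in H^1$ we write
\[
A[v]=\int v_x^2\,dx,\qquad \ell[v]=\kappa M[v],\qquad \theta_v(x)=\kappa\int_x^\infty v^2\,dy.
\]
Thus $\ell[Q]=\pi$, and $\theta_v$ decreases from $\ell[v]$ to $0$. We have $A[Q]=\sqrt3\pi/4<2$. We shall often use the elementary bound
\begin{equation}\label{sup}
v^4(x)\le4\kappa^{-1}\theta_v(x)A[v]\le 4M[v]A[v].
\end{equation}

\begin{lemma}\label{var}
For every $v\in H^1$,
\begin{equation}\label{GN}
E[v]\ge\frac12\Big(1-\frac{\ell[v]^2}{\pi^2}\Big)A[v].
\end{equation}
Moreover, suppose that $\limsup\ell[v_n]\le\pi$, $\limsup E[v_n]\le0$ and $A[v_n]\to A[Q]$. Then, along a subsequence, $v_n(\cdot+x_n)\to\pm Q$ in $H^1$ for some $x_n\in\R$.
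\end{lemma}
\begin{proof}
See \cite{W1} for \eqref{GN}, and \cite{W2} or \cite{M} for the compactness statement.
\end{proof}

Solutions of \eqref{gkdv} satisfy, in the sense of distributions,
\begin{equation}\label{law}
\partial_t(u^2)+\partial_xj[u]=0,\qquad j[u]=(u^2)_{xx}-3u_x^2+\tfrac53u^6.
\end{equation}
This is a direct computation for smooth solutions, and it extends to $H^1$ solutions by Theorem \ref{lwp}. Note that $j[v]\in H^{-1}$ for $v\in H^1$, and that $j[Q]=Q^2$.

Fix $\varphi\in C_0^\infty(\R)$, even, nonincreasing on $[0,\infty)$ and equal to $1$ near the origin. Put $\varphi_R=\varphi(\cdot/R)$. For $a\in C^2([0,\ell[v]])$ define the \emph{weighted flux}
\[
\J_a[v]=\int\Big\{-3a(\theta_v)v_x^2+\Big(\frac23a''+\frac53a\Big)(\theta_v)\,v^6\Big\}dx.
\]
Since $\partial_x\theta_v=-\kappa v^2$ and $\kappa^2/2=2/3$, two integrations by parts give
\begin{equation}\label{pair}
\lim_{R\to\infty}\langle j[v],\varphi_R\,a(\theta_v)\rangle=\J_a[v].
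\end{equation}
The pairings are bounded in terms of $\|v\|_{H^1}$ and $\|a\|_{C^2}$, uniformly for $R\ge1$. For the constant weight,
\begin{equation}\label{J1}
\J_1[v]=\frac23\int v^6\,dx-6E[v]=2A[v]-10E[v].
\end{equation}

\begin{lemma}\label{chain}
Let $u$ be an $H^1$ solution, $\theta(t,x)=\theta_{u(t)}(x)$ and $\Gamma\in C^3([0,\ell[u_0]])$. Then
\[
\lim_{R\to\infty}\int\varphi_R\big\{\Gamma(\theta(t_2,x))-\Gamma(\theta(t_1,x))\big\}dx=\kappa\int_{t_1}^{t_2}\J_{\Gamma'}[u(t)]\,dt.
\]
\end{lemma}
\begin{proof}
We have $\theta\in C_tH^1_{loc}$ and, by \eqref{law}, $\partial_t\theta=\kappa j[u]\in C_tH^{-1}$. Mollify $\theta$ in $x$, apply the chain rule and remove the mollifier. This gives $\frac d{dt}\int\varphi_R\Gamma(\theta)\,dx=\kappa\langle j[u],\varphi_R\Gamma'(\theta)\rangle$. Now integrate in time and use \eqref{pair}.
\end{proof}

\section{Construction of the weights and a flux inequality}\label{sec3}

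The results of this section concern a fixed function $v\in H^1$. We begin by completing a square.

\begin{lemma}\label{square}
Let $0\le b\in C^2([0,\ell[v]])$, and let $\gamma$ be bounded and piecewise continuous, with $b\gamma\in C^1([0,\ell[v]])$. Then
\[
\J_b[v]\le\int\Big(\frac23b''+\frac53b+(b\gamma)'+b\gamma^2\Big)(\theta_v)\,v^6\,dx.
\]
\end{lemma}
\begin{proof}
Since $3\kappa^2/4=1$, integrating the cross term by parts yields
\[
0\le3\int b(\theta_v)\Big(v_x+\frac\kappa2\gamma(\theta_v)v^3\Big)^2dx
=\int\Big\{3b(\theta_v)v_x^2+\big((b\gamma)'+b\gamma^2\big)(\theta_v)v^6\Big\}dx.
\]
Add this to the definition of $\J_b[v]$.
\end{proof}

For $\sigma,\theta\in(0,\pi)$ define
\begin{equation}\label{defB}
B_\sigma(\theta)=\sqrt{\sin\theta}\,\Big\{-\cos\sigma\sqrt{\sin\sigma}+\Big(1-\frac12\cos^2\sigma\Big)\int_\theta^\sigma\frac{dy}{\sqrt{\sin y}}\Big\},
\end{equation}
and set $B_\sigma(0)=0$. For $0<\theta\le\sigma$, uniformly for $\sigma$ in compact subsets of $(0,\pi)$,
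\begin{equation}\label{Bbounds}
|B_\sigma(\theta)|+|\partial_\sigma B_\sigma(\theta)|\lesssim\theta^{1/2},\qquad|B_\sigma'(\theta)|\lesssim\theta^{-1/2}.
\end{equation}

\begin{lemma}\label{weights}
The function $B_\sigma$ satisfies
\begin{equation}\label{ode}
B_\sigma'''+\tfrac32\cot\theta\,B_\sigma''+B_\sigma'=0
\end{equation}
and
\begin{equation}\label{values}
B_\sigma(\sigma)=-\tfrac12\sin2\sigma,\quad B_\sigma'(\sigma)=-1,\quad B_\sigma''(\sigma)=0,\quad B_\sigma'''(\sigma)=1.
\end{equation}
Moreover, $B_\sigma''<0$ on $(0,\sigma)$. In particular, $1+B_\sigma'\ge0$ on $(0,\sigma]$.
\end{lemma}
\begin{proof}
From \eqref{defB} we get $B_\sigma'=\frac12\cot\theta\,B_\sigma-1+\frac12\cos^2\sigma$. Differentiating,
\[
2\sin^2\theta\,B_\sigma''-\sin\theta\cos\theta\,B_\sigma'+B_\sigma=0.
\]
One more differentiation gives \eqref{ode}. Evaluating \eqref{defB} and these three identities at $\theta=\sigma$ gives \eqref{values}.

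By \eqref{ode}, the function $q=B_\sigma''$ solves
\[
q''+\frac32\cot\theta\,q'=\Big(\frac3{2\sin^2\theta}-1\Big)q.
\]
By \eqref{values}, it vanishes at $\sigma$ and is negative just to the left of $\sigma$. If it had a zero in $(0,\sigma)$, it would have a negative interior minimum. At that point the left-hand side above is nonnegative and the right-hand side is negative, which is impossible.
\end{proof}

We abbreviate $B=B_{\pi/2}$. This function is concave and positive on $(0,\pi/2)$ and vanishes at both endpoints. We fix $\theta_*\in(0,\pi/4)$ such that $B$ is increasing on $[0,2\theta_*]$.

Next we glue two of these functions. For $\sigma,\tau\in(0,\pi)$ put
\begin{equation}\label{defP}
P_{\sigma,\tau}(\theta)=
\begin{cases}
B_\sigma(\theta),&0<\theta\le\sigma,\\
B_\sigma(\sigma)+B_\tau(\tau)-B_\tau(\sigma+\tau-\theta),&\sigma\le\theta<\sigma+\tau.
\end{cases}
\end{equation}
By \eqref{values}, the two expressions agree at $\theta=\sigma$ together with three derivatives in $\theta$. Hence $P_{\sigma,\tau}(\theta)$ is $C^1$ in $(\sigma,\tau,\theta)$, and its first three derivatives in $\theta$ are jointly continuous.

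\begin{proposition}[Flux inequality]\label{flux}
Let $\sigma,\tau\in(0,\pi)$, $s>0$ and $v\in H^1$, with $s+\ell[v]<\sigma+\tau$. If $a=P_{\sigma,\tau}'(s+\cdot)$, then
\[
\J_a[v]\le6E[v].
\]
\end{proposition}
\begin{proof}
Let $b=1+P_{\sigma,\tau}'$. Let $\gamma=\cot\theta$ for $\theta\le\sigma$ and $\gamma=-\cot(\sigma+\tau-\theta)$ for $\theta>\sigma$. By Lemma \ref{weights}, $b\ge0$, and on each side of $\sigma$ we have
\[
\gamma'+\gamma^2=-1,\qquad b''+\tfrac32\gamma b'+b=1.
\]
The function $\gamma$ may jump at $\sigma$, but $b(\sigma)=b'(\sigma)=0$, so $b\gamma$ is $C^1$. Therefore
\[
\frac23b''+\frac53b+(b\gamma)'+b\gamma^2=\frac23\Big(b''+\frac32\gamma b'+b\Big)=\frac23.
\]
Lemma \ref{square}, applied to $b(s+\cdot)$ and $\gamma(s+\cdot)$, gives $\J_{1+a}[v]\le\frac23\int v^6\,dx$. Subtract \eqref{J1}.
\end{proof}

\begin{remark}
For $\sigma=\tau=\ell/2$, the integral of $P'_{\sigma,\tau}$ over $(0,\ell)$ equals $-\sin\ell$, which is positive when $\pi<\ell<2\pi$. An object of such mass moving to the right as a whole would have positive weighted flux. Proposition \ref{flux} forbids this when $E\le0$. The next section makes this reasoning rigorous.
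\end{remark}

\section{Interaction estimate and rigidity}\label{sec4}

From now on $u\in C([0,\infty);H^1)$ is a solution of \eqref{gkdv}. We write $\ell_0=\ell[u_0]$, $E_0=E[u_0]$, $A=A(t)=A[u(t)]$ and $\theta(t,x)=\theta_{u(t)}(x)$, and we assume
\begin{equation}\label{hyp}
\pi<\ell_0<2\pi,\qquad E_0\le0,\qquad A(t)\ge A_0>0\quad\text{for all }t\ge0.
\end{equation}
By \eqref{GN}, a global solution as in Theorem \ref{main} satisfies \eqref{hyp} with $A_0=\frac23|E_0|$. Constants may depend on $\ell_0$, $E_0$ and $A_0$. By \eqref{sup}, $\|u\|_{L^\infty_x}^4\lesssim A$.

\subsection{The center of the solution}

Fix $\delta\in(0,\pi/4)$ with $\ell_0\le2\pi-2\delta$. Fix a smooth $g\ge0$ with integral $1$ and support in $[\pi-\delta,\pi-\delta/2]$, and let $\Gamma(\theta)=\int_0^\theta g$. Define
\begin{equation}\label{defX}
X(t)=\int\big\{\Gamma(\theta(t,x))-\mathbf 1_{x<0}\big\}dx.
\end{equation}
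The set where $\pi-\delta\le\theta(t,\cdot)\le\pi-\delta/2$ is a compact interval. The function $\Gamma(\theta)$ takes values in $[0,1]$, and it equals $1$ to the left of this interval and $0$ to the right. So $X(t)$ belongs to the interval, and
\begin{equation}\label{halves}
\pi-\delta\le\kappa\int_{x>X}u^2\,dx\le\pi-\frac\delta2,\qquad\frac\delta2\le\kappa\int_{x<X}u^2\,dx\le\pi-\delta.
\end{equation}
By Lemma \ref{chain}, $X$ is $C^1$, with
\begin{equation}\label{speed}
\dot X=\kappa\J_g[u],\qquad|\dot X|\lesssim A.
\end{equation}

\subsection{Localized interaction functionals}

We fix two smooth cutoffs $\zeta_0:\R\to[0,1]$. The \emph{two-sided} cutoff equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. The \emph{one-sided} cutoff equals $1$ on $[-2,\infty)$ and vanishes on $(-\infty,-3]$. Given $h>0$ and either cutoff, set
\[
\zeta=\zeta_0\Big(\frac{x-X(t)}h\Big),\qquad v=\zeta u,\qquad w=u-v,\qquad\ell(t)=\ell[v(t)].
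\]
Let $\Omega=\{2h\le|x-X|\le3h\}$ in the two-sided case and $\Omega=[X-3h,X-2h]$ in the one-sided case. All errors will be measured by
\[
\K_h(t)=\int_\Omega(u_x^2+Au^2)\,dx.
\]

Suppose $h^2A\ge1$. Outside $\Omega$ one of $v$, $w$ equals $u$ and the other vanishes, so
\begin{equation}\label{split0}
|E_0-E[v]-E[w]|+|A-A[v]-A[w]|\lesssim\K_h\lesssim A.
\end{equation}
The function $w$ vanishes near $X$. By \eqref{halves} and \eqref{GN}, applied separately to its parts on the two sides of $X$, we have $E[w]\ge c_0A[w]$ for some $c_0>0$. Thus
\begin{equation}\label{split}
E[v]+c_0A[w]\le E_0+C\K_h.
\end{equation}

\begin{lemma}\label{local}
Assume $h^2A\ge1$ on a time interval $I$. Let $G(\theta,\ell)$ be defined for $0\le\theta\le\ell$, with $\ell$ in a compact interval containing $\ell(I)$. Suppose that $G$ is $C^1$, that $\partial_\theta^2G$ and $\partial_\theta^3G$ are continuous, and that
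\[
G(0,\ell)=G(\ell,\ell)=0,\qquad|G_\ell|\le H.
\]
In the two-sided case, assume also that $|G_\theta|\le H$. In the one-sided case, assume instead that
\begin{itemize}
\item $|G_\theta|\le H$ for $\theta\ge\pi/2$, and $G_\ell=0$ for $\theta\le\pi/4$;
\item $\theta(t,X+h)\le\pi/4$ and $\theta(t,\cdot)\in L^1(0,\infty)$ for $t\in I$.
\end{itemize}
Then $\Ss(t)=\int G(\theta_{v(t)}(x),\ell(t))\,dx$ satisfies, on $I$,
\[
\big|\dot\Ss-\kappa\J_{G_\theta(\cdot,\ell)}[v]\big|\lesssim H\K_h.
\]
\end{lemma}
\begin{proof}
Let $\chi=\zeta^2$. From \eqref{law} we find $\partial_t(v^2)+\partial_xj[v]=\partial_xF_1+F_0$, where
\begin{align*}
F_1&=3\chi_xuu_x+(\chi_{xx}-3\zeta_x^2)u^2+\tfrac53(\chi^3-\chi)u^6,\\
F_0&=-2\chi_{xx}uu_x+\chi_x\big(-3u_x^2+\tfrac53u^6-\dot Xu^2\big).
\end{align*}
Both functions are supported in $\Omega$. Since $h^{-2}+|\dot X|+u^4\lesssim A$,
\[
\|F_1\|_{L^1}+h\|F_0\|_{L^1}\lesssim\K_h.
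\]
We have $\partial_t\theta_v=\kappa(j[v]-F_1+\int_x^\infty F_0)$ and $\dot\ell=\kappa\int F_0$. The integrand of $\Ss$ is in $L^1$ by our assumptions, and the argument of Lemma \ref{chain} gives
\[
\kappa^{-1}\dot\Ss=\J_{G_\theta}[v]-\int G_\theta F_1\,dx+\int\Big\{G_\theta\int_x^\infty F_0\,dy+G_\ell\int F_0\,dy\Big\}dx.
\]
Here $G_\theta$ and $G_\ell$ are evaluated at $(\theta_v(x),\ell)$.

For $x<X-3h$ the expression in braces vanishes, because $\theta_v=\ell$ there and $(G_\theta+G_\ell)(\ell,\ell)=0$. For $x>X+3h$ it vanishes too, because $\int_x^\infty F_0=0$ and $G_\ell=0$ there. Finally, in the one-sided case, $F_1(x)$ and $\int_x^\infty F_0$ are zero unless $x<X$, and then $\theta_v(x)\ge\pi/2$. So in both cases the last two terms are at most $H\|F_1\|_{L^1}+12hH\|F_0\|_{L^1}$ in absolute value.
\end{proof}

\subsection{The interaction estimate}

Define the excess mass near the center by
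\[
\mu_h(t)=\Big(\kappa\int_{|x-X(t)|\le h}u^2(t,x)\,dx-\pi\Big)_+.
\]

\begin{proposition}[Interaction estimate]\label{inter}
For every $h>0$,
\[
\int_0^t\mu_hA\,dt'=o\Big(\int_0^tA\,dt'\Big)\qquad\text{as }t\to\infty.
\]
\end{proposition}
\begin{proof}
Since $\mu_h$ increases with $h$, we may assume $h^2A_0\ge1$. We use the two-sided cutoff. Let $\omega(\ell)$ be smooth, with $\omega=0$ for $\ell\le\pi/2$ and $\omega=1$ for $\ell\ge3\pi/4$. For small $s\in(0,\delta/2)$ and $\ell\le\ell_0$, put $\sigma=\ell/2+s$ and
\begin{align*}
m(\ell)&=P_{\sigma,\sigma}(s+\ell)-P_{\sigma,\sigma}(s),\\
G(\theta,\ell)&=\omega(\ell)\Big\{P_{\sigma,\sigma}(s+\theta)-P_{\sigma,\sigma}(s)-\frac{m(\ell)}\ell\,\theta\Big\}.
\end{align*}
Lemma \ref{local} applies with $H=C_s$. By \eqref{Bbounds} and \eqref{values}, for $\ell\ge\pi/2$,
\[
m(\ell)=-\sin(\ell+2s)-2B_\sigma(s)=-\sin\ell+O(\sqrt s).
\]
We claim that, with $c$ and $C$ independent of $s$ and $h$, and $C_s$ independent of $h$,
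\begin{equation}\label{mono}
\dot\Ss\le-c(\ell-\pi)_+A+C\sqrt s\,A+C_s\K_h.
\end{equation}

First note that \eqref{GN} and \eqref{split} imply
\begin{equation}\label{sub}
(\pi-\ell)A[v]+A[w]\lesssim\K_h\qquad\text{if }\ell\le\pi.
\end{equation}
If $\ell\le3\pi/4$, then $|\J_{G_\theta}[v]|\le C_sA[v]\le C_s\K_h$, and \eqref{mono} follows.

Now let $\ell\ge3\pi/4$. For small $s$ we have $|m|/\ell\le1/2$. Proposition \ref{flux}, \eqref{J1} and \eqref{split} give
\begin{align*}
\J_{G_\theta}[v]&\le\Big(6+\frac{10m}\ell\Big)E[v]-\frac{2m}\ell A[v]\\
&\le-c_0A[w]+\frac{2\sin\ell}\ell A[v]+C\sqrt s\,A+C\K_h.
\end{align*}
When $\ell\le\pi$, we conclude by \eqref{sub}. When $\pi\le\ell\le2\pi-2\delta$, we have $\sin\ell\le-c(\ell-\pi)$, and we conclude by \eqref{split0}. This proves \eqref{mono}.

Apply \eqref{mono} with $h$ replaced by $2^nh$, $n=1,\dots,N$. For each of these radii $(\ell-\pi)_+\ge\mu_h$ and $|\Ss|\lesssim2^nh$. The corresponding sets $\Omega$ are disjoint, so $\sum_n\K_{2^nh}\lesssim A$. Averaging in $n$ and integrating in time, we obtain
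\[
c\int_0^t\mu_hA\,dt'\le\Big(C\sqrt s+\frac{C_s}N\Big)\int_0^tA\,dt'+C2^Nh.
\]
Divide by $\int_0^tA\,dt'\ge A_0t$. Let $t\to\infty$, then $N\to\infty$, and finally $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
By \eqref{GN} we have $\ell_0\ge\pi$. If $\ell_0=\pi$, rescale so that $A[u_0]=A[Q]$ and apply Lemma \ref{var} to a constant sequence. This shows that $u$ is a soliton.

Suppose $\ell_0>\pi$. Precompactness and conservation of mass give $\inf_tA(t)>0$, so \eqref{hyp} holds. They also give $R$ such that, for all $t\ge0$,
\[
\kappa\int_{|x-x(t)|>R}u^2\,dx<\tfrac12\min\{\delta,\ell_0-\pi\}.
\]
By \eqref{halves}, $|X(t)-x(t)|\le R$. Hence $\mu_{2R}(t)\ge(\ell_0-\pi)/2$ for all $t$, which contradicts Proposition \ref{inter}.
\end{proof}

\section{Emergence of the soliton profile and blow-up}\label{sec5}

We keep assumption \eqref{hyp}. The goal of this section is to show that a single soliton forms and leaves the remaining mass behind. We first describe the solution at times when the excess mass is small.

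\begin{lemma}[Soliton profile]\label{profile}
For every $\varepsilon\in(0,1)$ there is $\alpha=\alpha(\varepsilon)\in(0,\varepsilon)$ with the following property. If $h^2A(t)\ge1/\alpha$ and $\mu_h(t)\le\alpha$, then at time $t$
\begin{gather}
\dot X\ge\frac A2,\qquad|E_0|\le\varepsilon A,\qquad\kappa\int_{|x-X|\le h}u^2\,dx\ge\pi-\varepsilon,\label{p1}\\
\int_{|x-X|\ge h/2}u_x^2\,dx+\sup_{|x-X|\ge h/2}u^4\le\varepsilon A.\label{p2}
\end{gather}
\end{lemma}
\begin{proof}
Take any $t_n$, $h_n$ with $h_n^2A(t_n)\to\infty$ and $\mu_{h_n}(t_n)\to0$. It is enough to obtain \eqref{p1} and \eqref{p2} for large $n$ along a subsequence. Set
\[
\lambda_n^2=A(t_n)/A[Q],\qquad u_n(x)=\lambda_n^{-1/2}u\big(t_n,X(t_n)+x/\lambda_n\big).
\]
The sequence $u_n$ is bounded in $H^1$, and $\lambda_nh_n\to\infty$. By the pigeonhole principle there are $R_n\to\infty$, with $3R_n\le\lambda_nh_n$, such that the $H^1$ norm of $u_n$ on $\{2R_n\le|x|\le3R_n\}$ tends to zero.

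Write $u_n=v_n+w_n$, using the two-sided cutoff at radius $R_n$. Then $\ell[v_n]\le\pi+o(1)$, so $E[v_n]\ge-o(1)$ by \eqref{GN}. On the other hand, the rescaled form of \eqref{split} reads
\[
E[v_n]+c_0A[w_n]+\lambda_n^{-2}|E_0|\le o(1).
\]
Hence all three terms tend to zero, and $A[v_n]\to A[Q]$ by \eqref{split0}. By Lemma \ref{var} we may assume that $v_n(\cdot+x_n)\to\pm Q$ in $H^1$. The sequence $x_n$ is bounded, by \eqref{halves}, so we may also assume $x_n\to x_*$.

By \eqref{sup}, $w_n\to0$ in $L^6\cap L^\infty$. Therefore $u_n\to\pm Q(\cdot-x_*)$ in $\dot H^1\cap L^6\cap L^\infty$. This proves every assertion except the first one in \eqref{p1}.

Along a further subsequence, $\theta_{u_n}\to\theta_1+\theta_Q(\cdot-x_*)$ pointwise, for some constant $\theta_1\in[0,\ell_0-\pi]$. The support of $g$ lies in $(\theta_1,\theta_1+\pi)$. By \eqref{speed}, \eqref{pair} and $j[Q]=Q^2$,
\[
\lambda_n^{-2}\dot X(t_n)=\kappa\J_g[u_n]\longrightarrow\kappa\int g(\theta_1+\theta_Q)Q^2\,dx=1.
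\]
Since $A[Q]<2$, the proof is complete.
\end{proof}

Next we show that the soliton overtakes the mass in front of it.

\begin{lemma}\label{front}
For all $\beta\in(0,1)$ and $h>0$ there is $t_0\ge0$ such that $\theta(t_0,X(t_0)-h)\le\pi+2\beta$.
\end{lemma}
\begin{proof}
Suppose that $\theta(t,X(t)-h)>\pi+2\beta$ for all $t$. This remains true if $h$ is enlarged. Define $\widetilde X$ as in \eqref{defX}, with $g$ replaced by a nonnegative function in $C_0^\infty(0,\beta)$ of integral $1$. Then $\widetilde X\ge X$ and, by Lemma \ref{chain},
\[
\frac{d\widetilde X}{dt}\le C_\beta\int_{\{\theta<\beta\}}u^6\,dx.
\]
Choose $\varepsilon\le\beta$ with $C_\beta M[u_0]\varepsilon\le1/4$. Let $\alpha=\alpha(\varepsilon)$, and enlarge $h$ so that $h^2A_0\ge1/\alpha$.

If $\mu_h(t)\le\alpha$, then $\theta(t,X+h)>2\beta-\alpha\ge\beta$. Thus $\{\theta<\beta\}\subset\{x>X+h\}$, and Lemma \ref{profile} gives $\frac d{dt}(\widetilde X-X)\le-A/4$. At all other times this derivative is at most $C_\beta'A$. Hence, for every $t$,
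\[
\frac d{dt}(\widetilde X-X)\le-\frac A4+\frac{C_\beta'+1}\alpha\,\mu_hA.
\]
Proposition \ref{inter} now gives $\widetilde X-X\to-\infty$, a contradiction.
\end{proof}

Fix $\varepsilon_0>0$ with $\varepsilon_0\le1/20$, $\kappa\sqrt{\varepsilon_0}\le\delta$ and $2\varepsilon_0\le\theta_*$. Let $\alpha_0=\alpha(\varepsilon_0)$. We call a pair $(t,h)$ \emph{admissible} if
\[
h^2A(t)\ge1/\alpha_0\qquad\text{and}\qquad\theta(t,X(t)-h)\le\pi+\alpha_0.
\]
For such a pair, \eqref{p1} and \eqref{p2} hold with $\varepsilon=\varepsilon_0$. In particular,
\begin{equation}\label{right}
\theta(t,X(t)+h)\le\alpha_0+\varepsilon_0\le\theta_*.
\end{equation}

Let $\psi$ be smooth, equal to $0$ on $(-\infty,-4]$ and to $1$ on $[-1,\infty)$, with $\psi'>0$ on $(-4,-1)$. We take $\psi'$ to be the sixth power of a smooth function, so that $|\psi'''|\lesssim(\psi')^{2/3}$. Put
\[
\M_h(t)=\kappa\int\psi\Big(\frac{x-X(t)}h\Big)u^2\,dx.
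\]
Then
\begin{equation}\label{sandwich}
\theta(t,X-h)\le\M_h(t)\le\theta(t,X-4h).
\end{equation}
In the rest of the paper $\K_h$ refers to the one-sided cutoff.

\begin{lemma}[Almost monotonicity]\label{kato}
Let $h=h(t)>0$ be $C^1$, with $0\le\dot h\le A_0/32$. Whenever $(t,h(t))$ is admissible,
\[
\frac d{dt}\M_{h(t)}(t)\le-\frac ch\K_h+Ch^{-7}A^{-2}.
\]
\end{lemma}
\begin{proof}
By \eqref{law},
\[
\frac h\kappa\frac d{dt}\M_h=\int\psi'\Big\{-3u_x^2+\Big(\frac53u^4-\dot X-\dot h\,\frac{x-X}h\Big)u^2\Big\}dx+h^{-2}\int\psi'''u^2\,dx.
\]
On the support of $\psi'$, the expression in round brackets is at most $A/8-A/2+A/8=-A/4$, by \eqref{p1} and \eqref{p2}. By Young's inequality, $h^{-2}|\psi'''|\le\frac18A\psi'+Ch^{-6}A^{-2}$. The result follows, since $\psi'\ge c$ on $[-3,-2]$.
\end{proof}

\begin{proposition}\label{trap}
For every $h_0>0$,
\[
\limsup_{t\to\infty}\theta(t,X(t)-h_0)\le\pi.
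\]
If $E_0<0$, then moreover $A(t)\to\infty$ as $t\to\infty$.
\end{proposition}
\begin{proof}
Let $0<\beta<\alpha_0/4$. It suffices to bound the upper limit by $\pi+3\beta$ for all large $h_0$. By Lemma \ref{front} and \eqref{sandwich}, there is $t_0$ with $\M_{h_0}(t_0)\le\pi+2\beta$. Set $h(t)=h_0+A_0(t-t_0)/32$. As long as $\M_{h(t)}(t)\le\pi+\alpha_0$, the pair $(t,h(t))$ is admissible, and Lemma \ref{kato} gives
\[
\M_{h(t)}(t)\le\pi+2\beta+Ch_0^{-6}\le\pi+3\beta.
\]
By continuity this bound holds for all $t\ge t_0$. The first assertion follows from \eqref{sandwich}.

In particular, $\mu_h(t)\to0$ for every $h$. Given $\varepsilon\in(0,1)$, choose $h$ with $h^2A_0\ge1/\alpha(\varepsilon)$. By Lemma \ref{profile}, $A(t)\ge|E_0|/\varepsilon$ for all large $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
If $T<\infty$, use Theorem \ref{lwp}. If $T=\infty$, use Proposition \ref{trap}.
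\end{proof}

\section{Decay on the right and blow-up in finite time}\label{sec6}

In this section we assume \eqref{hyp}, $E_0<0$ and \eqref{decay}, and we derive a contradiction. For $0<s\le\theta_*$ define
\[
\W_s(t)=\int_{\{\theta(t,x)\le\theta_*\}}\big\{B(s+\theta(t,x))-B(s)\big\}dx.
\]
This quantity measures the width of the right tail and takes the place of the variance in Glassey's argument. It is nonnegative, by the choice of $\theta_*$.

\subsection{Additional properties of the solution}

\begin{lemma}[Persistence of decay]\label{persist}
For every $t\ge0$ we have $\sqrt{\theta(t,\cdot)}\in L^1(0,\infty)$ and $\sup_s\W_s(t)<\infty$.
\end{lemma}
\begin{proof}
Let $s\in(0,1)$, $b=(s+\theta)^{-1/2}$ and $\gamma=(s+\theta)^{-1}$. Then $\frac23b''+(b\gamma)'+b\gamma^2=0$. By Lemma \ref{square} and \eqref{sup},
\[
\J_b[u]\le\frac53\int\frac{u^6}{\sqrt{s+\theta}}\,dx\lesssim A^{1/2}\int u^4\,dx\lesssim A.
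\]
Take a smooth $\eta\ge0$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Put $\Gamma_s(\theta)=2\eta(\theta)(\sqrt{s+\theta}-\sqrt s)$. The difference $\Gamma_s'-b$ is bounded in $C^2$ uniformly in $s$, so $\J_{\Gamma_s'}[u]\le CA$. Lemma \ref{chain} and monotone convergence give
\[
\int\Gamma_s(\theta(t,x))\,dx\le2\int\eta(\theta(0,x))\sqrt{\theta(0,x)}\,dx+C\int_0^tA\,dt'.
\]
The right-hand side is finite by \eqref{decay}. Letting $s\to0$ proves the first assertion. The second follows because $B(s+\theta)-B(s)\le B(\theta)\lesssim\sqrt\theta$, by concavity.
\end{proof}

The next lemma says that negative energy requires some excess mass close to the soliton.

\begin{lemma}\label{excess}
If $(t,h)$ is admissible, then
\[
\theta(t,X-h)\ge\pi+\frac cA-Ce^{-ch\sqrt A}.
\]
\end{lemma}
\begin{proof}
We omit $t$ from the notation. Let $y\in[X-h,X-h/2]$ and $p=u^2(y)/\sqrt A$. By \eqref{p2}, $p\le\sqrt{\varepsilon_0}$. Let $u_+$ equal $u$ on $[y,\infty)$ and let $u_-$ equal $u$ on $(-\infty,y]$. Extend each of them to the other half-line by $u(y)e^{-\sqrt A|x-y|}$. Each extension adds $p/2$ to the mass and $pA/2$ to the integral of the squared derivative.

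By \eqref{halves}, $\ell[u_-]\le\pi$, so $E[u_-]\ge0$. Hence
\[
E[u_+]\le E_0+\tfrac12pA,\qquad\ell[u_+]=\theta(y)+\tfrac12\kappa p,\qquad\tfrac12A\le A[u_+]\le2A,
\]
where the last lower bound comes from \eqref{p2}. Inserting these relations in \eqref{GN}, we get $\theta(y)-\pi\ge c_1/A-Cp$ for some $c_1>0$.

Put $f(y)=\theta(y)-\pi-c_1/A$. Since $f'=-\kappa p\sqrt A$, we have shown that $f'\le c\sqrt Af$ on $[X-h,X-h/2]$. Therefore
\[
f(X-h)\ge e^{-ch\sqrt A/2}f(X-h/2)\ge-Ce^{-ch\sqrt A/2}.\qedhere
\]
\end{proof}

\subsection{Decrease of the width}

We now work at the sequence of scales
\[
h_n=2^{-n},\qquad\nu_n=h_n^8,\qquad D_n(t)=\M_{h_n}(t)-\pi,\qquad n\ge N.
\]
The integer $N$ will be taken large, and all constants are independent of $N$, $n$ and $s$. By Proposition \ref{trap}, there is $t_*=t_*(N)$ such that
\begin{equation}\label{late}
\theta(t,X(t)-1)\le\pi+\nu_N,\qquad h_N^4A(t)\ge1\qquad\text{for }t\ge t_*.
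\end{equation}

Suppose that $t\ge t_*$, $n\ge N$ and $h_n^4A(t)\ge1$. For large $N$ the pair $(t,h_n)$ is then admissible. Also $h_n\sqrt A\ge A^{1/4}\ge2^N$, so the exponential term in Lemma \ref{excess} is negligible. That lemma, \eqref{sandwich} and Lemma \ref{kato} give
\begin{equation}\label{Dn}
D_n\ge\theta(t,X-h_n)-\pi\ge\frac{c_2}A,\qquad\dot D_n+\frac c{h_n}\K_{h_n}\le Ch_n^{-7}D_n^2,
\end{equation}
for some $c_2>0$.

\begin{lemma}\label{stage}
Let $N$ be large and $n\ge N$. Let $I=[t',t'']\subset[t_*,\infty)$ have length at most $1$. Suppose that
\begin{equation}\label{start}
D_n(t')\le\nu_n,\qquad h_n^4A(t')\ge1.
\end{equation}
Then $h_{n+1}^4A\ge1$ on $I$. If moreover $D_{n+1}\ge\nu_{n+1}$ on $I$, then
\begin{equation}\label{drop}
\W_s(t'')\le\W_s(t')+6\kappa E_0(t''-t')+Ch_n^{1/2}\qquad\text{for }0<s\le h_n^{17}.
\end{equation}
\end{lemma}
\begin{proof}
Write $h=h_n$. On any interval $[t',t]\subset I$ on which $h^4A\ge1$ and $D_n\le2\nu_n$, the bounds \eqref{Dn} give
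\[
D_n\le\nu_n+4Ch\nu_n\le\tfrac32\nu_n,\qquad h^4A\ge\tfrac12c_2h^{-4}\ge16.
\]
By continuity these estimates hold on all of $I$. This proves the first assertion. Integrating \eqref{Dn} and using $D_n\ge0$, we also obtain
\begin{equation}\label{Kint}
\int_I\K_h\,dt\lesssim h\nu_n=h^9.
\end{equation}

Now assume $D_{n+1}\ge\nu_{n+1}$ on $I$. Let $v=\zeta u$, with the one-sided cutoff at radius $h$. Since $4h_{n+1}=2h$, \eqref{sandwich} and \eqref{late} show that
\[
\nu_{n+1}\le\ell(t)-\pi\le\nu_N\qquad\text{on }I.
\]
Let $r=h^{17}$ and $0<s\le r$. For $\ell$ in the above range put $\tau=\ell+s+r-\pi/2$ and
\begin{align*}
m(\ell)&=P_{\pi/2,\tau}(s+\ell)-B(s),\\
G(\theta,\ell)&=P_{\pi/2,\tau}(s+\theta)-B(s)-m(\ell)\Gamma(\theta),
\end{align*}
with $\Gamma$ as in \eqref{defX}. Then $G(0,\ell)=G(\ell,\ell)=0$. By \eqref{defP},
\[
G(\theta,\ell)=
\begin{cases}
B(s+\theta)-B(s),&\theta\le\pi/2-s,\\
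B_\tau(\tau)-B_\tau(\ell+r-\theta)-B(s)-m(\ell)\Gamma(\theta),&\theta\ge\pi/2-s.
\end{cases}
\]
Moreover, by \eqref{values} and \eqref{Bbounds}, for large $N$,
\begin{equation}\label{mpos}
m(\ell)=\tfrac12\sin\big(2(\ell-\pi+s+r)\big)-B_\tau(r)-B(s)\ge2^{-9}h^8-Ch^{17/2}\ge0.
\end{equation}
From these formulas and \eqref{Bbounds} we have $|G|\lesssim1$ and $|G_\ell|\lesssim r^{-1/2}$. We also have $|G_\theta|\lesssim r^{-1/2}$ for $\theta\ge\pi/2$, and $G_\ell=0$ for $\theta\le\pi/4$. In view of \eqref{right} and Lemma \ref{persist}, Lemma \ref{local} applies with $H=Ch^{-17/2}$.

For $x\ge X-2h$ we have $v=u$ and $\theta_v=\theta$. For $x\le X-2h$ both $\theta_v$ and $\theta$ exceed $\pi$, by \eqref{Dn}, and so lie outside the support of $g$. Thus $\kappa\J_g[v]=\kappa\J_g[u]=\dot X\ge0$. Proposition \ref{flux}, \eqref{mpos} and \eqref{split} now give
\[
\J_{G_\theta}[v]\le6E[v]-m(\ell)\J_g[v]\le6E_0+C\K_h.
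\]
By Lemma \ref{local} and \eqref{Kint},
\[
\Ss(t'')-\Ss(t')\le6\kappa E_0(t''-t')+Ch^{-17/2}h^9.
\]

It remains to compare $\Ss$ with $\W_s$. Their integrands are bounded uniformly. They agree for $x\ge X+h$, by \eqref{right}, and both vanish for $x\le X-3h$. Hence $|\Ss-\W_s|\lesssim h$ on $I$, and \eqref{drop} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Suppose $T=\infty$, so that the results of this section apply. Fix $t\ge t_*$ and set $t_N=t$. By \eqref{late} and \eqref{sandwich}, condition \eqref{start} holds with $n=N$ and $t'=t_N$.

Assume that $t_n\in[t,t+1]$ has been defined and satisfies \eqref{start}. Let $t_{n+1}$ be the first time in $[t_n,t+1]$ at which $D_{n+1}\le\nu_{n+1}$. By Lemma \ref{stage}, this time satisfies \eqref{start} with $n+1$ in place of $n$. If there is no such time, set $t_{n+1}=t+1$ and stop. The construction stops after finitely many steps, because $A(t_n)\ge h_n^{-4}$ and $A$ is bounded on $[t,t+1]$.

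Each interval $[t_n,t_{n+1}]$ either is a single point or satisfies all the hypotheses of Lemma \ref{stage}. Summing \eqref{drop}, we find that for all sufficiently small $s>0$, depending on $t$,
\[
\W_s(t+1)\le\W_s(t)-6\kappa|E_0|+C2^{-N/2}.
\]
Fix $N$ so large that $C2^{-N/2}\le3\kappa|E_0|$. This also fixes $t_*$. Given a positive integer $L$, apply the last inequality at $t=t_*,t_*+1,\dots,t_*+L-1$ with a common small value of $s$. Since $\W_s\ge0$, we get
\[
3\kappa|E_0|L\le\sup_s\W_s(t_*).
\]
The right-hand side is finite by Lemma \ref{persist}, while $L$ is arbitrary. This contradiction shows that $T<\infty$.
\end{proof}

\end{document}
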